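# Accuracy of Complex and Real Trajectory Sums for Wavepackets on the Heisenberg Time Scale

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the semiclassical formulae that propagate a gaussian wavepacket with complex or real trajectories, for a class of nonlinear, fully chaotic kicked systems on the torus. We prove that the complex formula has error at most $C\hbar T$ for all $T\le\varepsilon/\hbar$. This is a fixed fraction of the Heisenberg time, at which the number of trajectories is exponential in $1/\hbar$. Higher order terms reduce the error to $e^{-\gamma/\hbar}$ in the whole range. The two non-gaussian formulae with real trajectories have error at most $C(\sqrt\hbar+\hbar T)$, and an explicit factor makes them as accurate as the complex one. The Van Vleck propagator obeys the bound $C\hbar T$ in operator norm. For weakly perturbed cat maps we show that the order $\hbar T$ is attained.

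## 1. Introduction

In the semiclassical limit the propagated wavepacket $\psi(x_f,T)$ is a sum over classical trajectories ending at $x_f$. For a gaussian initial state these trajectories are complex, and the sum is the formula $\psi_{\rm CT}$ of Huber, Heller and Littlejohn [2]. De Aguiar, Baranger, Jaubert, Parisio and Ribeiro [1] rederived it and obtained from it two non-gaussian approximations with real trajectories, $\psi_{x_fq}$ and $\psi_{x_fp}$. Their numerical tests favoured the complex formula. They gave no error bounds, and they selected the contributing trajectories by heuristic rules.

Such formulae are hardest to justify when the motion is chaotic. The number of trajectories grows exponentially with $T$, and adding their errors in absolute value gives nothing after a time of order $\log(1/\hbar)$. Numerical and statistical arguments have long indicated that the sums stay accurate much longer [3,4]. Rigorous results on wavepackets in unstable systems, however, are confined to logarithmic times [5,6], as are the long time trace formulae of [7,8]. The longest range we know for a proved approximation of this kind is $T\sim\hbar^{-1/2}$, reached by Schubert [9] for special WKB states on surfaces of constant negative curvature. We return to these works in section 8.

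Our purpose is to reach $T\sim1/\hbar$. For the systems defined below we shall find constants $C,\varepsilon>0$ such that, for all small $\hbar$, all positions $(q,p)$ of the packet and all $1\le T\le\varepsilon/\hbar$,

$$
\|\psi-\psi_{\rm CT}\|_N\le C\hbar T,\qquad
\|\psi-\psi_{x_fq}\|_N+\|\psi-\psi_{x_fp}\|_N\le C(\sqrt\hbar+\hbar T).\tag{1.1}
$$

The method is to run the saddle point approximation backwards. We show that a sum over trajectories equals, up to an exponentially small error, an exact path integral with a weight inserted. Unitarity then bounds this integral regardless of the number of trajectories. Sections 2 and 3 prepare the argument. Sections 4, 5 and 6 apply it to complex trajectories, real trajectories and the Van Vleck propagator. Section 7 shows that the first bound in (1.1) is sharp.

We take a unit mass kicked at integer times by the potential

$$
V(x)=-\tfrac12Kx^2+W(x),\qquad u(x)\equiv K-W''(x)>0 .\tag{1.2}
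$$

Here $K$ is a positive integer and $W$ is real analytic with period 1. No other smallness of $W$ is required. The classical map is $p_{t+1}=p_t-V'(x_t)$, $x_{t+1}=x_t+p_{t+1}$. Taken modulo 1 it is an Anosov map of the torus, since its tangent matrix has positive entries and unit determinant.

The quantum map on the line is $U=e^{-i\hat p^2/2\hbar}e^{-iV/\hbar}$. We set $\hbar=1/2\pi N$ with $N$ even, so that the Heisenberg time is $N$. States on the torus are functions of $x=0,1/N,\dots,(N-1)/N$, with $\|\phi\|_N^2=N^{-1}\sum_x|\phi(x)|^2$. They are obtained from Schwartz functions by

$$
\Pi\phi(x)=\sum_{\nu\in\mathbb Z}\phi(x+\nu).
$$

The kick has period 1 on this lattice. Free motion multiplies the Fourier mode $e^{2\pi ikx}$ by $e^{-i\pi k^2/N}$, which has period $N$ in $k$. Hence $\Pi U=U_N\Pi$ with $U_N$ unitary.

The initial packet has width $b=\sqrt{\hbar/\beta}$, with $\beta>0$ fixed:

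$$
\psi_0(x)=\mathcal N\exp\frac i\hbar\Big[p(x-q/2)+\frac{i\beta}2(x-q)^2\Big],\qquad \mathcal N=b^{-1/2}\pi^{-1/4}.\tag{1.3}
$$

The exact state is $\psi=U_N^T\Pi\psi_0$, and its norm tends to 1 as $\hbar\to0$. The letters $C$ and $\gamma$ denote positive constants that depend only on $K,W,\beta$ and may change from line to line. We use the convention $0^0=1$.

## 2. Weighted paths and classical trajectories

### 2.1 Path integrals with a weight

For a path $\mathbf x=(x_0,\dots,x_{T-1})$ ending at $x_T=x_f$, put $w=x_0-q$ and

$$
\mathcal S(\mathbf x)=\sum_{t=0}^{T-1}\Big[\tfrac12(x_{t+1}-x_t)^2-V(x_t)\Big],\qquad
\Phi=\mathcal S+p(x_0-q/2)+\frac{i\beta}2w^2 .
$$

Given a weight $g(\mathbf x)$, we define

$$
I[g](x_f)=\mathcal N(2\pi i\hbar)^{-T/2}\int g(\mathbf x)\,e^{i\Phi(\mathbf x)/\hbar}\,d\mathbf x .\tag{2.1}
$$

The integral is regularized by a factor $\exp(-\epsilon'\sum x_t^2)$ with $\epsilon'\to0$. Thus $\psi=\Pi I[1]$, and a product weight gives $I[\prod_t g_t(x_t)]=Ug_{T-1}\cdots Ug_0\psi_0$.

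Choose $\rho,\kappa>0$ such that $W$ is holomorphic near $|{\rm Im}\,x|\le4\rho$ and ${\rm Re}\,u\ge\kappa$ there. By "the strip $r$" we mean the paths with $|{\rm Im}\,x_t|<r$ for all $t$. Let $\mathcal A_r$ consist of the functions on this strip of the form

$$
f=\sum_j\prod_tf_{j,t}(x_t),\qquad \|f\|_r=\inf\sum_j\prod_t\sup|f_{j,t}|<\infty .\tag{2.2}
$$

The factors are holomorphic with period 1, and the infimum is over all such representations. This is a commutative Banach algebra of the type studied by Varopoulos [10]. Its norm dominates the supremum. Cauchy's inequality, applied factor by factor, gives

$$
\|\partial^\alpha f/\alpha!\|_r\le\rho^{-|\alpha|}\|f\|_{r+\rho}.
$$

We abbreviate $\mathcal A=\mathcal A_{3\rho}$ and $\|f\|=\|f\|_{3\rho}$.

The merit of this norm is that the operator $U_N[f]=\sum_jU_Nf_{j,T-1}\cdots U_Nf_{j,0}$ has norm at most $\|f\|_{2\rho}$, for every $T$. We also have

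$$
|w^m\psi_0|\le(C\hbar m)^{m/2}\mathcal Ne^{-\beta w^2/4\hbar},
$$

and the periodization of $\mathcal Ne^{-\beta w^2/4\hbar}$ has bounded norm. Therefore

$$
\|\Pi I[w^mf]\|_N\le C(C\hbar m)^{m/2}\|f\|_{2\rho}.\tag{2.3}
$$

The passage from finite to infinite sums in (2.2) is justified by the absolutely convergent contours of section 3.3.

### 2.2 The Hessian

The Hessian of $\Phi$ is $M=D-J$. The matrix $J$ has ones next to the diagonal and zeros elsewhere, while $D$ is diagonal with

$$
D_0=1+u(x_0)+i\beta,\qquad D_t=2+u(x_t)\quad(t\ge1).
$$

In the strip $4\rho$ we have ${\rm Re}\,M\ge\kappa$ and $|\det M|^{\pm1}\le C^T$. We use the branch of $(\det M)^{1/2}$ that is positive on real positive matrices.

The leading minors of $M$ obey the linearized equation of motion. Along a trajectory, therefore,

$$
\det M=\frac{\partial x_f}{\partial x_i}+i\beta\frac{\partial x_f}{\partial p_i}=m_{qq}+im_{qp}\equiv m_+ ,
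$$

where $m_{qq},m_{qp}$ are the scaled tangent matrix elements of [1].

The norms of the entries in any row of $D^{-1}J$ add up to at most $2/(2+\kappa)$. The series $G=M^{-1}=\sum_l(D^{-1}J)^lD^{-1}$ thus converges in $\mathcal A$, and

$$
\sum_{t'}\|G_{tt'}\|\le\Gamma\equiv(2+\kappa)/\kappa .\tag{2.4}
$$

This is where hyperbolicity enters. The same bound holds for $G^0$, obtained by setting $\beta=0$, and for $G^D$, the inverse of the matrix $M^D$ with row and column 0 deleted.

If $d$ is diagonal with $\Gamma\max_t\|d_t\|\le\frac12$, expanding ${\rm Tr}\log(1+Gd)$ gives

$$
\Big\|\log\frac{\det(M+d)}{\det M}\Big\|\le2\Gamma\sum_t\|d_t\| .\tag{2.5}
$$

### 2.3 The contributing trajectories

Since $\mathcal S$ is uniformly convex, exactly one real trajectory on the line joins $x_i$ to $x_f$. We call its action $S(x_f,x_i)$ and its initial momentum $p_i=-\partial S/\partial x_i$. Complex trajectories with given ends, and critical points of $\Phi$, are unique within the strip $4\rho$. Indeed, the Hessian averaged along the segment joining two solutions has positive definite real part, and so is invertible.

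Let us move the initial point of a trajectory by $\zeta$, keeping $x_f$ fixed. The displacements satisfy $\eta_0=\zeta$, $\eta_T=0$ and

$$
\eta_t=G^D_{t1}\zeta+\sum_{t'}G^D_{tt'}\big[W'(x_{t'}+\eta_{t'})-W'(x_{t'})-W''(x_{t'})\eta_{t'}\big].\tag{2.6}
$$

We read this as an equation for elements $\eta_t\in\mathcal A$, the bracket being defined by its Taylor series. By (2.4) it is a contraction for the norm $\sum_t\|\eta_t\|$ when $\zeta$ lies in a small disc independent of $T$. Its solution is holomorphic in $\zeta$, with $\sum_t\|\eta_t\|\le C|\zeta|$.

It follows that $S$ continues analytically in $x_i$. Along the displaced trajectory, $S_{ii}=\partial^2S/\partial x_i^2$ is the value on the original trajectory of

$$
\sigma(\zeta)=1+u(x_0+\zeta)-\eta_1'(\zeta)\in\mathcal A .\tag{2.7}
$$

This function is holomorphic and bounded uniformly in $T$. Schur's formula gives $\sigma(0)^{-1}=G^0_{00}$ and $(\sigma(0)+i\beta)^{-1}=G_{00}$, so both inverses are bounded in $\mathcal A$. On real trajectories $\kappa\le S_{ii}\le C$.

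Now define

$$
F(x_i)=S(x_f,x_i)+p(x_i-q/2)+\frac{i\beta}2(x_i-q)^2,\qquad \delta(x_f)=p_i(x_f,q)-p .
$$

We have $F'(q)=-\delta$ and $F''=S_{ii}+i\beta$, and $F'''$ is bounded. If $|\delta|\le\delta_0$, a small constant, then $F'$ has a zero $y_0=q+w$ with $w=\delta/F''(q)+O(\delta^2)$. The trajectory $\mathbf y$ starting there has momentum $p+i\beta w$. It is the critical point of $\Phi$, and it stays within $C|\delta|$ of a real trajectory. Moreover

$$
{\rm Im}\,F(y_0)=\frac{\beta\delta^2}{2|F''(q)|^2}+O(\delta^3)\ge\gamma|w|^2 .\tag{2.8}
$$

Our selection rule keeps this trajectory, and no other, for every winding number $\nu$ with $|\delta(x+\nu)|\le\delta_0$. We call this set of $\nu$ the window, and we define

$$
\Psi[g](x)=\mathcal N\sum_{\nu\in{\rm window}}g(\mathbf y)\,m_+^{-1/2}e^{iF(y_0)/\hbar},\qquad \psi_{\rm CT}=\Psi[1].\tag{2.9}
$$

Each term of $\psi_{\rm CT}$ is the complex trajectory formula of [1,2] at $x_f=x+\nu$. Since $\partial\delta/\partial x_f=1/\det M^D$, the number of $\nu$ per unit interval of $\delta$ grows exponentially with $T$, and is at most $C^T$.

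## 3. The saddle point expansion and its inverse

### 3.1 The inverse series

Let $\langle\cdot\rangle_\pm$ denote the formal gaussian average in $\xi$, computed by Wick's rule with $\langle\xi_t\xi_{t'}\rangle_\pm=\pm i\hbar G_{tt'}(\mathbf x)$. Write $v_{tl}=W^{(l)}(x_t)/l!$. The saddle point expansion of (2.1) multiplies the leading term by the value at $\mathbf y$ of

$$
\mathcal Qg(\mathbf x)=\Big\langle g(\mathbf x+\xi)\exp\Big[-\frac i\hbar\sum_t\sum_{l\ge3}v_{tl}\xi_t^l\Big]\Big\rangle_+ .\tag{3.1}
$$

We introduce a second series,

$$
\mathcal Pg(\mathbf x)=\Big\langle g(\mathbf x+\xi)\Big[\frac{\det M(\mathbf x+\xi)}{\det M(\mathbf x)}\Big]^{1/2}\exp\Big[\frac i\hbar\sum_t\sum_{l\ge3}(l-1)v_{tl}\xi_t^l\Big]\Big\rangle_- .\tag{3.2}
$$

Both have the form $\mathcal Q=\sum\hbar^k\mathcal Q_k$, $\mathcal P=\sum\hbar^k\mathcal P_k$, with $\mathcal Q_0=\mathcal P_0=1$. Their terms are differential operators with periodic coefficients, independent of $q,p,x_f$.

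Let us show that $\mathcal P$ inverts $\mathcal Q$. Order by order this is an identity rational in $i\beta$ and holomorphic in $\mathbf x$. We may therefore fix $T$, replace $i\beta$ by a positive number, and test it at real points on $f\in C_c^\infty$. Then $\Phi$ is real and $\mathbf y\mapsto\mathbf j=\nabla\Phi(\mathbf y)$ is a diffeomorphism of $\mathbb R^T$. Put

$$
B(\mathbf x,\mathbf y)=\Phi(\mathbf x)-\Phi(\mathbf y)-\nabla\Phi(\mathbf y)\cdot(\mathbf x-\mathbf y),
$$

$$
g(\mathbf x)=(-2\pi i\hbar)^{-T/2}\int f(\mathbf y)\det M(\mathbf y)^{1/2}e^{-iB(\mathbf x,\mathbf y)/\hbar}d\mathbf y .
$$

Since $d\mathbf j=\det M\,d\mathbf y$, the function $ge^{i\Phi/\hbar}$ is the inverse Fourier transform in $\mathbf j$ of $f(\det M)^{-1/2}e^{i(\Phi-\mathbf j\cdot\mathbf y)/\hbar}$. Fourier inversion gives exactly

$$
\det M(\mathbf y)^{1/2}(2\pi i\hbar)^{-T/2}\int g(\mathbf x)e^{iB(\mathbf x,\mathbf y)/\hbar}d\mathbf x=f(\mathbf y).
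$$

In both integrals the only stationary point is $\mathbf x=\mathbf y$. By ordinary stationary phase, $g$ has the expansion $\mathcal Pf$, locally uniformly with all derivatives. For large $\mathbf x$, integration by parts makes $g$ smaller than any power of $\hbar/|\mathbf x|$. Applying stationary phase to the second integral, we conclude that

$$
\mathcal Q\mathcal P=1\tag{3.3}
$$

as formal series in $\hbar$.

### 3.2 The size of the coefficients

Let $r$ be $2\rho$ or $3\rho$, and let $f\in\mathcal A_{r+\rho}$. Expanding $(w+\xi_0)^m$, we can write either $\mathcal P(w^mf)$ or $\mathcal Q(w^mf)$ as

$$
\sum_{j=0}^m\binom mjw^{m-j}\sum_{k\ge j/2}\hbar^kf_{jk},\qquad f_{00}=f .\tag{3.4}
$$

The inner series is the average (3.1) or (3.2) with $\xi_0^jf(\mathbf x+\xi)$ in place of $g(\mathbf x+\xi)$. We shall bound it by comparison with $T$ uncoupled sites.

The coefficient of $\xi^\alpha$ in $f(\mathbf x+\xi)$ has norm at most $\rho^{-|\alpha|}\|f\|_{r+\rho}$. To bound the same coefficient in the ratio of determinants, set $\xi_t=0$ whenever $\alpha_t=0$. At most $|\alpha|$ variables remain, so (2.5) and Cauchy's inequality give the bound $C^{|\alpha|}$. A multi-index splits in two in at most $2^{|\alpha|}$ ways. Hence the product of these two factors is majorized, coefficient by coefficient, by $\|f\|_{r+\rho}\prod_t(1-A\xi_t)^{-1}$ for a constant $A$.

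We enlarge $A$ so that also $(l-1)\|v_{tl}\|\le A^l$. Then $\sum_k\hbar^k\|f_{jk}\|_r$ is majorized by

$$
\|f\|_{r+\rho}\Big\langle\xi_0^j\exp\sum_t\mathcal E(\xi_t)\Big\rangle,\qquad
\mathcal E(\xi)=\sum_{l\ge1}(A\xi)^l+\frac1\hbar\sum_{l\ge3}(A\xi)^l ,
$$

where the contractions are now $\hbar\|G_{tt'}\|$.

Consider a connected component of a Wick graph, with $e$ lines. Choose a spanning tree, bound each remaining line by $\Gamma$, and sum the positions of the vertices starting from the leaves. By (2.4) the result is at most $\Gamma^e$ if the component contains the vertex $\xi_0^j$, and at most $T\Gamma^e$ otherwise. These are precisely the values given by the contraction $\hbar\Gamma\delta_{tt'}$. The average is thus majorized by $Z_jZ_0^{T-1}$, where $Z_j=\langle\xi^je^{\mathcal E(\xi)}\rangle$ is a one-variable average with variance $\hbar\Gamma$.

Put $\xi=\sqrt\hbar\,s$, so that $\mathcal E=(1+A^2s^2)\sum_{l\ge1}(A\sqrt\hbar s)^l$. For complex $\sqrt\hbar$ with $|\sqrt\hbar s|$ below a small constant, $|\mathcal E|\le1+s^2/4\Gamma$. By Cauchy's inequality the coefficient of $\hbar^k$ in $Z_j$, for $k\ge1$, is at most

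$$
C^k\int s^{2k}e^{-s^2/4\Gamma}ds\le(Ck)^k .
$$

The constant term of $Z_0$ is 1. For $k\ge1$ the coefficient of $\hbar^k$ in $Z_0^{T-1}$ is therefore at most

$$
\sum_{n=1}^kT^n\sum_{\substack{k_1+\dots+k_n=k\\k_i\ge1}}\prod_i(Ck_i)^{k_i}\le C^k\sum_{n=1}^kT^nk^{k-n}\le C^k(T+k)^k .
$$

Here we used $k_i^{k_i}\le2^{k_i}k^{k_i-1}$ and the fact that $k$ has fewer than $2^k$ compositions. Since $Z_j$ starts at order $\hbar^{j/2}$ or higher, multiplying the two series gives

$$
\|f_{jk}\|_r\le C^kk^{j/2}(T+k)^{k-j/2}\|f\|_{r+\rho}.\tag{3.5}
$$

The dependence on $T$ is only polynomial at each order.

### 3.3 The remainder

From now on $L=\lfloor\varepsilon/\hbar\rfloor$ and $T\le L$. The small number $\varepsilon$ is fixed last, and the constants $C$ do not depend on it. We take $\hbar$ so small that $\hbar L\ge\varepsilon/2$ and $1/\hbar\le2^L$. Note that $e^{-\gamma/\hbar}\le(\varepsilon/\gamma)^L$. In this subsection we can afford to lose factors $C^L$.

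Let $g$ be holomorphic in the strip $2\rho$, with $|g|\le(1+|w|)^L$. We move the integration in (2.1) to

$$
x_t=y_t+\xi_t,\qquad \xi_t=s_t+i\theta\chi(s_t),\qquad s_t\in\mathbb R .
$$

Here $\theta>0$ is small, $\chi(s)=s$ for $|s|\le1$, and $\chi(s)={\rm sgn}\,s$ otherwise. The regularization allows this move, and the bounds below allow the regularization to be removed afterwards. Write $\omega(s)=s\chi(s)=\min(s^2,|s|)$. With $\xi_T=0$ we have

$$
B(\mathbf y+\xi,\mathbf y)=\frac{i\beta}2\xi_0^2+\sum_t\Big[\tfrac12(\xi_{t+1}-\xi_t)^2+R(y_t,\xi_t)\Big],
$$

$$
R(y,\xi)=\tfrac12K\xi^2-W(y+\xi)+W(y)+W'(y)\xi .
$$

The first term has nonnegative imaginary part. So do the kinetic terms, because $\chi$ is monotone. For real $y$,

$$
{\rm Im}\,R=\theta\chi(s)\int_0^su(y+s')\,ds'+O(\theta^2\chi^2)\ge(\theta\kappa-C\theta^2)\,\omega(s).
$$

Also $|\partial R/\partial y|\le C\omega(s)$, so a small imaginary part of $y$ does no harm. Choosing first $\theta$ and then $\delta_0$ small, we obtain a constant $\gamma_1>0$ with

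$$
{\rm Im}\,B(\mathbf y+\xi,\mathbf y)\ge\gamma_1\sum_t\omega(s_t).\tag{3.6}
$$

On the contour $|g|\le C^Le^{L|s_0|}\le C^Le^{\gamma_1\omega(s_0)/4\hbar}$, provided $\varepsilon\le\gamma_1/4$. The Jacobian is at most $2^T$, and $\int e^{-\gamma\omega(s)/\hbar}ds\le C\sqrt\hbar$.

*Outside the window.* We take for $\mathbf y$ the real trajectory from $q$ to $x_f$, so that $\Phi(\mathbf y+\xi)=\Phi(\mathbf y)-\delta\xi_0+B$ with $\Phi(\mathbf y)$ real. We shift $\xi_0$ further by $-i\mu\,{\rm sgn}\,\delta$. The linear term gains the imaginary part $\mu|\delta|$. For small $\mu$, the change in $B$ is at most

$$
C\mu(|s_0|+|s_1|+\mu)\le\tfrac12\gamma_1[\omega(s_0)+\omega(s_1)]+C\mu^2 .
$$

With $\mu$ a small multiple of $\delta_0$ we get $|I[g]|\le C^Le^{-\mu|\delta|/2\hbar}$. There are at most $C^T$ winding numbers per unit of $\delta$, so all these terms together are at most $(C\varepsilon)^L$.

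*Inside the window.* We take for $\mathbf y$ the complex trajectory, so that $\Phi(\mathbf y+\xi)=F(y_0)+B$. By (2.8), $|e^{iF(y_0)/\hbar}|\le1$. For a small fixed $r_1$, the part of the contour with $|s|_\infty>r_1$ contributes at most $C^Le^{-\gamma/\hbar}$. On the rest $\xi=(1+i\theta)s$. Using this last expression for all $s\in\mathbb R^T$, consider

$$
\Theta(\tau)=g(\mathbf y+\tau\xi)\exp\big[iB(\mathbf y+\tau\xi,\mathbf y)/\tau^2\hbar\big],\qquad |\tau|\le2r_1/|s|_\infty .
$$

In this disc $B/\tau^2$ differs from $\frac12\xi\cdot M\xi$ by at most $Cr_1|s|^2$. Letting $s\to0$ in (3.6) shows that ${\rm Im}\,\frac12\xi\cdot M\xi\ge\gamma_1|s|^2$. Hence $|\Theta|\le C^Le^{-\gamma_1|s|^2/2\hbar}$ if $r_1$ is small.

We expand $\Theta$ in $\tau$ through order $2n-1$ and put $\tau=1$. Cauchy's inequality bounds the Taylor remainder where $|s|_\infty\le r_1$, and the Taylor polynomial where $|s|_\infty>r_1$, by

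$$
C^L(|s|/r_1)^{2n}e^{-\gamma_1|s|^2/2\hbar}.
$$

The integral of this, multiplied by $\hbar^{-T/2}$, is at most $C^L(C\hbar n)^n$. The Taylor polynomial, integrated over all $s$, gives the first $n$ terms of (3.1) times $(\det M)^{-1/2}$. The branch is the one chosen in section 2.2, because the matrices with ${\rm Re}\,M>0$ and ${\rm Im}[(1+i\theta)^2M]>0$ form a convex set containing the real positive ones.

Summing over the window, we arrive at

$$
\Big\|\Pi I[g]-\sum_{k<n}\hbar^k\Psi[\mathcal Q_kg]\Big\|_N\le C^L\varepsilon^n,\qquad 1\le n\le L .\tag{3.7}
$$

## 4. Approximation with complex trajectories

Estimate (3.7) is useful only when $n$ is comparable to $L$. To remove the intermediate terms we need a bound on $\Psi$ itself, free of the factor $C^T$.

Let $f\in\mathcal A$ and $0\le m\le L$, and set

$$
g=\sum_{k<L}\hbar^k\mathcal P_k(w^mf).
$$

By (3.4) and (3.5), $|\mathcal P_k(w^mf)|\le(CL)^k(1+|w|)^L\|f\|$ in the strip $2\rho$. We apply (3.7) to the $k$th term with $n=L-k$. Each error is at most $(C\hbar L)^kC^L\varepsilon^{L-k}\|f\|$. By (3.3) the main terms add up to exactly $\Psi[w^mf]$. Therefore

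$$
\|\Psi[w^mf]-\Pi I[g]\|_N\le(C\varepsilon)^L\|f\| .\tag{4.1}
$$

The sum over trajectories has become a quantum evolution. We can now use (2.3), which together with (3.5) gives

$$
\|\Pi I[g]\|_N\le C\|f\|\sum_{j=0}^m\binom mj(C\hbar m)^{(m-j)/2}\sum_{j/2\le k<L}C^k(\hbar k)^{j/2}(2\varepsilon)^{k-j/2}.
$$

Since $k^{j/2}\le m^{j/2}e^{k/2}$, the inner sum is at most $2(C\hbar m)^{j/2}$ for small $\varepsilon$. The error in (4.1) can be absorbed as well. The quantity $(\hbar m)^{m/2}$ decreases on $0\le m\le L$, and so it exceeds $(\varepsilon/2)^{L/2}\ge(C\varepsilon)^L$. We obtain

$$
\|\Psi[w^mf]\|_N\le C(C\hbar m)^{m/2}\|f\|,\qquad 0\le m\le L .\tag{4.2}
$$

This inequality expresses the cancellation among the exponentially many trajectories, and all our upper bounds follow from it.

Let $\ell_k=\mathcal Q_k1$. By (3.5), $\|\ell_k\|\le[C(T+k)]^k$. We define

$$
\psi^{(n)}_{\rm CT}=\sum_{k<n}\hbar^k\Psi[\ell_k],
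$$

so that $\psi^{(1)}_{\rm CT}=\psi_{\rm CT}$. Equation (3.7) with $g=1$ gives $\|\psi-\psi_{\rm CT}^{(L)}\|_N\le(C\varepsilon)^L$. Using (4.2) on the terms with $n\le k<L$, we find

$$
\|\psi-\psi^{(n)}_{\rm CT}\|_N\le C\sum_{k=n}^{L}[C\hbar(T+k)]^k ,
$$

where the term $k=L$ accounts for $(C\varepsilon)^L$. The ratio of successive terms is at most $2eC\varepsilon\le\frac12$. Hence

$$
\boxed{\;\|\psi-\psi^{(n)}_{\rm CT}\|_N\le[C\hbar(T+n)]^n,\qquad 1\le T,n\le\varepsilon/\hbar .\;}\tag{4.3}
$$

The case $n=1$ is the first bound in (1.1). The case $n=L$ gives an error at most $e^{-\gamma/\hbar}$ throughout the range. In particular, the selection rule of section 2.3 is correct to exponential accuracy.

For later use we note that the same geometric sum, applied to (4.1) with $m=0$, gives

$$
\|\Psi[f]-U_N[f]\Pi\psi_0\|_N\le C\hbar T\|f\| .\tag{4.4}
$$

## 5. Approximations with real trajectories

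### 5.1 The two formulae and their correction

Let $x_*$ be either $q$, or the point $q_i$ determined by $p_i(x_f,q_i)=p$. If we replace $F$ by its quadratic Taylor polynomial at $x_*$, the contribution of a winding number becomes

$$
\mathcal N\,m_+^{-1/2}\exp\frac i\hbar\Big[F-\frac{F'^2}{2F''}\Big]_{x_*}.\tag{5.1}
$$

For $x_*=q$ we have $F'=p-p_i$, and for $x_*=q_i$ we have $F'=i\beta(q_i-q)$. With $S_{ii}=\beta m_{qq}/m_{qp}$, these are the formulae of sections 3.2 and 3.3 of [1]. Their sums over all $\nu$ are $\psi_{x_fq}$ and $\psi_{x_fp}$. We write $\psi_*$ for either one.

We also define $\psi_*^+$, by multiplying each term (5.1) by

$$
1-\frac\Delta2\,\frac{\partial\log m_+}{\partial x_i}+\frac{i\Delta^3}{6\hbar}\,\frac{\partial^3S}{\partial x_i^3},\qquad \Delta=-\frac{F'(x_*)}{F''(x_*)} .\tag{5.2}
$$

The derivatives are taken at fixed $x_f$, and only the real trajectory is needed to compute them.

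Since $\kappa\le S_{ii}\le C$, the distance $|q_i-q|$ is comparable to $|\delta|$. In both cases the imaginary part of the bracket in (5.1) is then at least $\gamma\delta^2$. The terms outside the window therefore total at most $(C\varepsilon)^L$, with or without the factor (5.2).

### 5.2 Comparison with the complex trajectory

Inside the window put $\zeta=x_*-y_0$. For $x_*=q$ this is $-w$. For $x_*=q_i$ it is the small solution of

$$
\int_0^\zeta\sigma(\zeta')\,d\zeta'=i\beta w .
$$

Because $\sigma(0)^{-1}$ is bounded in $\mathcal A$, a contraction argument solves this equation in $\mathcal A$. In both cases $\zeta(w)$ is a bounded holomorphic function with values in $\mathcal A$, on a disc independent of $T$, and $\zeta(0)=0$.

The derivative of $F-F'^2/2F''$ is $F'^2F'''/2F''^2$. The ratio of (5.1) to the corresponding term of $\psi_{\rm CT}$ is thus

$$
\exp\Big[-\frac12\log\frac{m_+(y_0+\zeta)}{m_+(y_0)}+\frac i\hbar\int_{y_0}^{y_0+\zeta}\frac{F'^2F'''}{2F''^2}\,dx_i\Big].\tag{5.3}
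$$

By (2.5), (2.6) and (2.7), the logarithm, the integral and the coefficients in (5.2) are all values on $\mathbf y$ of bounded holomorphic $\mathcal A$-valued functions of $w$. The integral is $\frac16F'''\zeta^3+O(\zeta^4)$. With or without (5.2), the ratio therefore has the form

$$
\big[a(w)+w^3a_1(w)/\hbar\big]\exp\big[w^3a_2(w)/\hbar\big],\qquad a(0)=1,
$$

where $a,a_1,a_2$ are functions of the same kind.

We replace $w$ by $\tau w$ and $\hbar$ by $\tau^2\hbar$, and expand in $\tau$. The coefficient of $\tau^l$ is

$$
\sum_{n=0}^l\hbar^{-n}w^{l+2n}c_{ln},\qquad \|c_{ln}\|\le C^{l+1}/n!\,.
$$

For $1\le l<l_0\equiv\lfloor L/3\rfloor$ we can apply (4.2), since $l+2n\le L$. Using $l^n/n!\le e^l$, we find that this order contributes at most $C(C\hbar l)^{l/2}$ to the norm. For small $\varepsilon$ these bounds decrease geometrically with $l$.

For the remainder we use the circle $|\tau|=r_2/|w|$, on which the ratio is at most $C\hbar^{-1}e^{Cr_2|w|^2/\hbar}$. We choose $r_2$ so that $Cr_2$ is less than half the constant in (2.8), and we take $\delta_0$ small enough that $|w|\le r_2/2$. The remainders of all the trajectories then add up to at most

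$$
C^L\sup_w\,(|w|/r_2)^{l_0}e^{-\gamma|w|^2/2\hbar}\le C^L\varepsilon^{l_0/2}\le e^{-L}\le\hbar .
$$

The order $l=0$ is $\psi_{\rm CT}$. In (5.3) the order $l=1$ comes from

$$
-\frac\zeta2\,\frac{\partial\log m_+}{\partial x_i}+\frac{i}{6\hbar}F'''\zeta^3 .
$$

The factor (5.2) cancels it, because $\Delta=-\zeta+O(\zeta^2)$. We conclude that

$$
\boxed{\;\|\psi_*-\psi_{\rm CT}\|_N\le C\sqrt\hbar,\qquad \|\psi_*^+-\psi_{\rm CT}\|_N\le C\hbar,\qquad T\le\varepsilon/\hbar .\;}\tag{5.4}
$$

Neither bound grows with time. Combined with (4.3), they give the second bound in (1.1), and also $\|\psi-\psi_*^+\|_N\le C\hbar T$.

## 6. The Van Vleck propagator

The argument is not tied to gaussian states. Fix $x_0=x_i$ and let the weights depend only on $x_1,\dots,x_{T-1}$. Define

$$
\mathcal K[f](x_f,x_i)=(2\pi i\hbar)^{-T/2}\int f\,e^{i\mathcal S/\hbar}\,dx_1\cdots dx_{T-1}.
$$

Let $z_t$ be the integers with $z_0=0$, $z_1=1$ and $z_{t+1}=(2+K)z_t-z_{t-1}$. The shift $x_t\to x_t+z_t$ changes $\mathcal S$ by $(z_T-z_{T-1})x_f-x_i$ plus half an integer. Since $N$ is even, for $x_f$ on the lattice this gives

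$$
\mathcal K[f](x_f+z_T,x_i)=e^{-2\pi iNx_i}\,\mathcal K[f](x_f,x_i).
$$

We apply this kernel to a smooth function of compact support with prescribed lattice values, and periodize. Summing over multiples of $z_T$ by Poisson's formula, we get

$$
(U_N[f]\phi)(x)=\frac1N\sum_{x_i}\sum_{\nu=0}^{z_T-1}\mathcal K[f](x+\nu,x_i)\,\phi(x_i).\tag{6.1}
$$

The $z_T\le C^T$ values of $\nu$ label the trajectories from $x_i$ to $x$ on the torus. Let $U_{\rm VV}[f]$ be the operator obtained from (6.1) by replacing $\mathcal K[f]$ with

$$
f(\mathbf y)\,\big(2\pi i\hbar\,\partial x_f/\partial p_i\big)^{-1/2}e^{iS/\hbar},
$$

evaluated on the real trajectory $\mathbf y$. Then $U_{\rm VV}[1]$ is the Van Vleck propagator, and $\partial x_f/\partial p_i=\det M^D$.

Section 3 applies with $M^D$ in place of $M$ and $\xi_0=0$. No window is needed, since the saddles are real and the sum is finite. The bound (3.7) now holds for each entry of the kernel, and hence in operator norm. Section 4 applies with $m=0$, using $\|U_N[f]\|\le\|f\|_{2\rho}$ in place of (2.3). It gives first $\|U_{\rm VV}[f]\|\le C\|f\|$, and then

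$$
\boxed{\;\big\|U_N^T-U_{\rm VV}[1]\big\|\le C\hbar T,\qquad T\le\varepsilon/\hbar .\;}\tag{6.2}
$$

The higher order bounds (4.3) carry over in the same way.

## 7. The weakly perturbed cat map

To see that the order $\hbar T$ is attained, replace $W$ by $\lambda W$, with $W$ not constant and $\lambda$ small. The constants above can be taken uniform in $\lambda$. From (4.3) with $n=2$ and from (4.4),

$$
\psi-\psi_{\rm CT}=\hbar\,U_N[\ell_1]\Pi\psi_0+O(\hbar^2T^2).
$$

We denote by a bar the average over $(q,p)\in[0,1]^2$. Integrating first over $p$ and then over $q$ shows that $\Pi\psi_0(x)\,\Pi\psi_0(x')^*$ has average $\delta_{xx'}$. Taking the scalar product with $\psi$, averaging, and using the Schwarz inequality, we obtain

$$
\Big(\overline{\|\psi-\psi_{\rm CT}\|_N^2}\Big)^{1/2}\ge\hbar\,|{\rm tr}\,\ell_1|-C\hbar^2T^2,\qquad
{\rm tr}f\equiv\frac1N{\rm Tr}\big(U_N^{-T}U_N[f]\big).\tag{7.1}
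$$

Note that $|{\rm tr}f|\le\|f\|$. Writing $W_t$ for $W(x_t)$, Wick's rule gives

$$
\ell_1=\frac{i\lambda}8\sum_tW_t''''G_{tt}^2+i\lambda^2\sum_{t,t'}W_t'''W_{t'}'''\Big(\frac18G_{tt}G_{tt'}G_{t't'}+\frac1{12}G_{tt'}^3\Big).
$$

Let $\hat G$ be the constant matrix $G$ at $\lambda=0$. Its entries decay exponentially in $|t-t'|$. Far from both ends, $\hat G_{tt}$ tends to $\hat g=(K^2+4K)^{-1/2}$. We insert

$$
G_{tt'}=\hat G_{tt'}+\lambda\sum_{t''}\hat G_{tt''}W''_{t''}\hat G_{t''t'}+O(\lambda^2).
$$

Up to an error $O(\lambda^3T)$ in $\mathcal A$, the function $\ell_1$ is then a sum of terms that involve one or two times each.

The one-time terms are multiples of $W_t''''$, whose trace tends to $\int_0^1W''''dx=0$. For the others we use Egorov's theorem on the torus [11]. It implies that, for smooth periodic $f_1,f_2$ and fixed $d\ge0$,

$$
{\rm tr}\,[f_1(x_t)f_2(x_{t+d})]=\frac1N{\rm Tr}\,(U_N^{-d}f_2U_N^df_1)\longrightarrow\int f_1(x_0)f_2(x_d)\,dx_0\,dp_0
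$$

as $N\to\infty$. The limit is continuous in $\lambda$. At $\lambda=0$ and $d\ge1$, the point $x_d$ is an integer multiple of $x_0$ plus $z_dp_0$, so the limit vanishes when $f_2$ has zero mean.

The exponential decay of $\hat G$ allows us to pass to these limits under the sums. At order $\lambda^2$ only the terms with equal times survive. Per unit time they give

$$
i\lambda^2\hat g^3\int_0^1\Big[\frac14W''''W''+\frac5{24}W'''^2\Big]dx=-\frac{i\lambda^2\hat g^3}{24}\int_0^1W'''^2\,dx\ne0 .
$$

More precisely, the upper limit as $N,T\to\infty$ of the distance from $T^{-1}{\rm tr}\,\ell_1$ to this number is $o(\lambda^2)$. By (7.1), for every sufficiently small $\lambda\neq0$ there are $\gamma_\lambda,\varepsilon_\lambda,T_0>0$ such that, for large $N$,

$$
\Big(\overline{\|\psi-\psi_{\rm CT}\|_N^2}\Big)^{1/2}\ge\gamma_\lambda\hbar T,\qquad T_0\le T\le\varepsilon_\lambda/\hbar .\tag{7.2}
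$$

Thus the uncorrected formula converges whenever $\hbar T\to0$, and it fails to converge when $T$ is a small fixed multiple of $1/\hbar$. By (5.4) the same is true of the real formulae.

## 8. Summary and discussion

For the chaotic systems (1.2) we have turned the formulae $\psi_{\rm CT}$, $\psi_{x_fq}$ and $\psi_{x_fp}$ of [1] into proved approximations. They hold for every initial position of the packet, up to a fixed fraction of the Heisenberg time. The complex formula has error at most $C\hbar T$, this order is attained, and the corrected sum (4.3) is exponentially accurate. The real formulae stay within $C\sqrt\hbar$ of the complex one. The advantage of complex trajectories reported in [1] is therefore limited here: for $T$ beyond $\hbar^{-1/2}$ the error bounds have the same order, and with the factor (5.2) they have the same order at all times in the range.

Several ingredients have earlier forms. The formulae of [1] were extended to more dimensions in [12]. The pairing of real trajectories with complex saddles was developed and tested numerically by Pal, Vyas and Tomsovic [13]. Formal $\hbar$ corrections such as $\ell_1$ appear in [14,15], and Kaplan [4] used a cubic correction similar in spirit to (5.2). Majorants and optimal truncation are standard in analytic stationary phase [16]. What we add is the control of the inverse series (3.2) in the norm (2.2), with polynomial dependence on $T$, and the resulting bound (4.2).

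The closest rigorous work is Schubert's [9]. He too writes the approximation as the exact evolution of a modified object and then uses unitarity. His construction relies on constant curvature and reaches $\hbar^{-1/2}$. He mentions the time $1/\hbar$, coherent states and variable curvature as desirable extensions. Our result has the analogues of all three, but for maps, so it does not contain his theorem.

For nonlinear Anosov maps, Faure [7] proved the trace formula up to any multiple of $\log(1/\hbar)$. Faure and Tsujii [17] constructed from the classical dynamics a "natural quantization" whose trace formula has an exponentially decaying remainder, and showed that it is close to the Toeplitz quantization for small $\hbar$. Their maps are more general than ours. Their statements concern traces and classical correlation functions, whereas (4.3) and (6.2) compare the trajectory sums directly with the usual quantum evolution, at the sharp rate.

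Our results have definite limits. The proof uses analyticity and the condition $V''<0$, which excludes caustics, so it does not cover the quartic oscillator of [1]. We have not computed $\varepsilon$, and we prove nothing beyond $\varepsilon/\hbar$. Finally, the lower bound (7.2) includes the overall phase of the wave function. Kaplan [4] argues that, apart from such a phase, the mean error in a chaotic system grows only like $\hbar\sqrt T$ before the Heisenberg time. That prediction is compatible with our bounds, and it remains unproved.
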